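\documentclass[a4paper, 10pt]{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\title{A note on injective operator spaces with small projection constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{abstract}
We show that for $\epsilon$ below a universal threshold, every $(1+\epsilon)$-injective operator space is $(1+C\epsilon)$-completely isomorphic to an injective one. In particular, a real or complex $\PP_{\lambda}$ Banach space with $\lambda$ close to $1$ is isomorphic to a $\PP_{1}$ space, whatever its dimension.
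\end{abstract}

\maketitle

\section{Introduction}

A Banach space is called a $\PP_{\lambda}$ space if it is the range of a projection of norm at most $\lambda$ on every Banach space containing it. By the work of Goodner, Nachbin, Kelley \cite{kelley} and Hasumi \cite{hasumi}, the $\PP_{1}$ spaces are exactly the spaces $C(\Omega)$ with $\Omega$ compact and extremally disconnected. Whether every $\PP_{\lambda}$ space is isomorphic to a $\PP_{1}$ space is an old open problem (see \cite{zippinsurvey}). It has an obvious analogue for operator spaces, where the case $\lambda = 1$ is also well understood \cite{choieffros}, \cite{hamana}, \cite{ruan}, \cite{youngson}. For $\lambda$ close to $1$, positive answers were given by M. Zippin \cite{zippin} for finite-dimensional Banach spaces, and by D. Amir \cite{amir} and J. Isbell and Z. Semadeni \cite{isbell} for spaces which are already of the form $C(\Omega)$. D. Alspach and W. Johnson \cite{alspach} treated the predual problem for subspaces of $L^{1}$. On the noncommutative side, A. Kitaev \cite{kitaev} proved that an almost idempotent unital completely positive map on a \emph{matrix algebra} almost factors through a C*-algebra. We know of no result covering all $\PP_{\lambda}$ spaces for some $\lambda > 1$. In this note we settle the problem \emph{for all $\lambda$ close enough to $1$}, for Banach spaces and operator spaces alike, with no assumption of dimension, duality or unit and with a linear estimate. Kitaev's factorization then extends to all Hilbert spaces. Our threshold is not explicit, and the method says nothing about large values of $\lambda$.

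The starting point is the idea which A. Freslon applied in \cite{freslon} to multipliers of discrete quantum groups: trade an almost completely contractive map for a unital completely positive map on the ambient algebra $\B(H)$, and control the errors in $L^{2}$-norm. Applied to a projection $P$, it shows that the product $P(xy^{*}z)$ is almost associative, a fact found by Kitaev in the unital case. We then make the product associative by Newton's method, as in \cite{johnson} and \cite{raeburn}. The linearized equation is solved in the spirit of the vanishing theorems of Christensen, Effros and Sinclair \cite{ces}. The difficulty is that there is at that stage neither an algebra nor a unit.

\section{Definitions and notations}

Our general references are \cite{blm} and \cite{paulsen}. We write u.c.p. for unital completely positive. The constants implicit in the symbol $O(\cdot)$ are universal, and so are the thresholds implicit in the words ``small enough''.

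\begin{definition}
An operator space $X\subset \B(H)$ is \emph{$\lambda$-injective} if there is a projection $P$ from $\B(H)$ onto $X$ with $\|P\|_{cb}\leqslant \lambda$. It is \emph{injective} if it is $1$-injective.
\end{definition}

By the Arveson-Wittstock extension theorem, this does not depend on the embedding. A \emph{ternary ring of operators} (TRO) is a closed subspace $Z\subset \B(K_{2}, K_{1})$ such that $ZZ^{*}Z\subset Z$. We may and will assume that $ZK_{2}$ and $Z^{*}K_{1}$ are total. Any operator space $Z\subset \B(K_{2}, K_{1})$ has an \emph{injective envelope} $Z\subset I(Z)\subset \B(K_{2}, K_{1})$. It is \emph{rigid}: the only complete contraction of $I(Z)$ fixing $Z$ pointwise is the identity. It is also \emph{essential}: a complete contraction on $I(Z)$ is completely isometric as soon as its restriction to $Z$ is. The injective envelope of an operator system $S$ carries a C*-algebra structure for which $S$ is an operator subsystem. In an algebra with two distinguished projections $p_{1} + p_{2} = 1$, elements commuting with $p_{1} - p_{2}$ are called \emph{even} and elements anticommuting with it are called \emph{odd}.

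A multilinear map $g$ between operator spaces acts on matrices by
\begin{equation*}
g(x^{1}, \dots, x^{p})_{ij} = \sum g(x^{1}_{il_{1}}, x^{2}_{l_{1}l_{2}}, \dots, x^{p}_{l_{p-1}j}),
\end{equation*}
and we keep the same letter for these amplifications. The supremum of their norms is $\|g\|_{cb}$. It is also the completely bounded norm of $g$ on the Haagerup tensor product $\otimes_{h}$, which we do not complete. A matrix of norm less than $1$ over $E_{1}\otimes_{h}\dots\otimes_{h}E_{p}$ is a product $x^{1}\odot\dots\odot x^{p}$ of contractive matrices, and these can be made square by adding zero rows and columns. For trilinear maps $g$ and $g'$, we denote by $g\circ_{i}g'$ the $5$-linear map obtained by inserting $g'$ in the $i$-th variable of $g$.

Finally, we fix a free ultrafilter $\U$ on the integers. Given operator spaces $E_{n}$ and a sequence of positive integers $\kk = (k_{n})$, we write $E^{\kk}$ for the ultraproduct of the spaces $M_{k_{n}}(E_{n})$. A sequence of multilinear maps $g_{n}$ with $\sup\|g_{n}\|_{cb} < \infty$ induces maps $g$ between these ultraproducts, and $\lim_{\U}\|g_{n}\|_{cb} = 0$ if and only if $g = 0$ for every $\kk$.

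\section{Preliminaries}

We will pass from completely bounded to completely positive maps in two ways. The first one is \cite[Lemma 8.1]{paulsen} followed by Arveson's extension theorem. The second one is also well known, and we give the argument used in \cite{freslon}.

\begin{proposition}\label{prop:ucp}
\begin{enumerate}
\item A complete contraction from $\B(K_{2}, K_{1})$ to itself extends to a u.c.p. map on $\B(K_{1}\oplus K_{2})$ which fixes the two coordinate projections.
\item Let $A$ be a unital C*-algebra and let $u : A\to \B(H)$ be unital and hermitian, with $\|u\|_{cb}\leqslant 1+\epsilon$. Then $u$ is within $2\epsilon$ of a u.c.p. map in completely bounded norm.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of (2)]
Write $u = \eta^{*}\pi(\cdot)\xi$, where $\pi$ is a unital representation and $\|\xi\|, \|\eta\|\leqslant \sqrt{1+\epsilon}$, and put $\gamma_{\pm} = (\xi\pm\eta)/2$. Since $u$ is hermitian, $u = \gamma_{+}^{*}\pi(\cdot)\gamma_{+} - \gamma_{-}^{*}\pi(\cdot)\gamma_{-}$. Hence $1 + \gamma_{-}^{*}\gamma_{-} = \gamma_{+}^{*}\gamma_{+}\leqslant 1+\epsilon$. Dropping the second term costs at most $\epsilon$, and so does replacing $\gamma_{+}$ by the isometry $\gamma_{+}\vert\gamma_{+}\vert^{-1}$.
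\end{proof}

Here are three other results from the literature which will be needed.

\begin{theorem}\label{thm:quoted}
\begin{enumerate}
\item (Christensen, Effros, Sinclair \cite{ces}) Let $B$ be a unital C*-algebra and let $W$ be an operator space. There are a faithful unital representation $\pi : B\to \B(L)$ and a complete isometry $J : B\otimes_{h}W\otimes_{h}B\to \B(L)$ such that $J(bzb') = \pi(b)J(z)\pi(b')$.
\item (Christensen \cite{christensen}) Let $\pi$ and $\rho$ be representations of a C*-algebra on $K$ and $L$, and let $V\in \B(K, L)$. There is an intertwiner $V'$ from $\pi$ to $\rho$ such that $\|V - V'\|\leqslant \|\rho(\cdot)V - V\pi(\cdot)\|_{cb}$.
\item (Pt\'ak \cite{ptak}) If all the self-adjoint elements of a unital Banach $*$-algebra have real spectrum, then $x\mapsto \mathrm{r}(x^{*}x)^{1/2}$ is a C*-seminorm, $\mathrm{r}$ being the spectral radius.
\end{enumerate}
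\end{theorem}

We also recall that for elements $a, b, z$ of a unital C*-algebra with $\|a\|, \|b\| < 1$,
\begin{equation}\label{eq:triangular}
\left\|\begin{pmatrix} a & z \\ 0 & b\end{pmatrix}\right\|\leqslant 1 \quad\Longleftrightarrow\quad \|(1-aa^{*})^{-1/2}z(1-b^{*}b)^{-1/2}\|\leqslant 1.
\end{equation}
The next fact goes back to \cite{hamana}.

\begin{lemma}\label{lem:hamana}
Let $S$ be an operator system and let $D$ be a unital C*-algebra. If $j : S\to D$ and $\phi : D\to I(S)$ are u.c.p. maps such that $\phi\circ j$ is the inclusion, then $j(S)$ lies in the multiplicative domain of $\phi$.
\end{lemma}

\begin{proof}
Embed $D$ unitally in some $\B(L)$ and extend $j$ to $I(S)$ and $\phi$ to $\B(L)$. By rigidity, $\phi\circ j = \id$. Two applications of Kadison's inequality give $x^{*}x = \phi(j(x^{*}x))\geqslant \phi(j(x)^{*}j(x))\geqslant x^{*}x$ for all $x\in I(S)$.
\end{proof}

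Our last tool turns an inequality in the ultraproducts into maps defined at each index $n$.

\begin{lemma}\label{lem:extension}
Let $u_{n} : E_{n}\to \B(L_{n})$ and $v_{n} : E_{n}\to \B(H_{n})$ be uniformly completely bounded linear maps. Assume that $\|v(x)\|\leqslant \|u(x)\|$ for all $\kk$ and all $x\in E^{\kk}$. Then there are complete contractions $\Theta_{n} : \B(L_{n})\to \B(H_{n})$ such that $\lim_{\U}\|\Theta_{n}u_{n} - v_{n}\|_{cb} = 0$.
\end{lemma}

\begin{proof}
By assumption, there are $\theta_{n} > 0$ with $\lim_{\U}\theta_{n} = 0$ such that, for every matrix $x$ over $E_{n}$,
\begin{equation*}
\|v_{n}(x)\|\leqslant \|u_{n}(x)\| + \theta_{n}^{2}\|x\|\leqslant (1+\theta_{n})\max(\|u_{n}(x)\|, \theta_{n}\|x\|).
\end{equation*}
Thus $(u_{n}(x), \theta_{n}x)\mapsto (1+\theta_{n})^{-1}v_{n}(x)$ extends to a complete contraction from $\B(L_{n})\oplus_{\infty}E_{n}$ to $\B(H_{n})$. Its restriction to the first summand is the required map.
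\end{proof}

\section{Ranges of almost completely contractive projections}

The model for our result is the following ternary version of the theorem of Choi and Effros.

\begin{theorem}[Youngson \cite{youngson}]
The range of a completely contractive projection $P$ on a C*-algebra, endowed with the product $P(xy^{*}z)$, is completely isometrically isomorphic to a TRO.
\end{theorem}

\begin{theorem}\label{thm:main}
There are constants $\epsilon_{0}, C > 0$ with the following property. Let $0 < \epsilon\leqslant \epsilon_{0}$ and let $P$ be a projection on $\B(H)$ with range $X$ and $\|P\|_{cb}\leqslant 1+\epsilon$. Then there are an injective TRO $Z$ and a linear bijection $\iota : X\to Z$ such that $\|\iota\|_{cb}, \|\iota^{-1}\|_{cb}\leqslant 1 + C\epsilon$. Moreover, for all $k$ and all contractions $x, y, z\in M_{k}(X)$,
\begin{equation}\label{eq:product}
\|\iota^{-1}(\iota(x)\iota(y)^{*}\iota(z)) - P(xy^{*}z)\|\leqslant C\epsilon.
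\end{equation}
\end{theorem}

The order of the estimate is optimal, since $X$ is always $\|\iota\|_{cb}\|\iota^{-1}\|_{cb}$-injective. The proof occupies six lemmata, for which we fix some notations. Set $\lambda = 1+\epsilon\leqslant 2$ and $B = M_{2}(\B(H))$, with its diagonal projections $p_{1}$ and $p_{2}$. We place $X$ in the upper right corner of $B$ and set
\begin{equation*}
Y = X + X^{*}, \qquad S = \C p_{1} + \C p_{2} + Y, \qquad Q\begin{pmatrix} a & x \\ y^{*} & b\end{pmatrix} = \begin{pmatrix} 0 & P(x) \\ P(y)^{*} & 0\end{pmatrix}.
\end{equation*}
Then $Q$ is a projection onto $Y$ with $\|Q\|_{cb}\leqslant \lambda$. Proposition \ref{prop:ucp} provides a u.c.p. map $\Phi$ on $B$ which fixes $p_{1}$ and $p_{2}$ and is equal to $\lambda^{-1}Q$ on odd elements.

For a multilinear map $g$ on $Y$, put $g^{\dagger}(y_{1}, \dots, y_{p}) = g(y_{p}^{*}, \dots, y_{1}^{*})^{*}$. A completely bounded trilinear map $m : Y^{3}\to Y$ will be called \emph{admissible} if $m^{\dagger} = m$ and if $m$ is equivariant for the action of the circle on $Y$ by conjugation by the unitaries $\zeta p_{1} + p_{2}$. The basic example is $m_{0}(a, b, c) = Q(abc)$. The lack of associativity of $m$ is measured by
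\begin{equation*}
t(m) = \max_{i = 1, 2}\|m\circ_{i}m - m\circ_{i+1}m\|_{cb}.
\end{equation*}
We begin with an $L^{2}$ computation, in which an almost invariant u.c.p. map replaces the invariant state of \cite{freslon}.

\begin{lemma}\label{lem:associator}
$t(m_{0}) = O(\epsilon)$.
\end{lemma}

\begin{proof}
We work in $M_{k}(B)$ for an arbitrary $k$. Let $\Phi = V^{*}\rho(\cdot)V$ be a Stinespring dilation and set $\delta(b) = \rho(b)V - Vb$ and $\Lambda(b) = \Phi(b) - b$. Expanding gives
\begin{equation}\label{eq:leibniz}
\delta(ab) = \rho(a)\delta(b) + \delta(a)b, \qquad \Lambda(ab) = \Lambda(a)b + a\Lambda(b) + \delta(a^{*})^{*}\delta(b).
\end{equation}
The map $\Psi = \epsilon\sum_{j\geqslant 1}\lambda^{-j}\Phi^{j}$ is u.c.p. and is equal to $(1+\lambda)^{-1}Q$ on odd elements. Since $\Psi\Phi = \lambda\Psi - \epsilon\Phi$, we have $\|\Psi\Lambda\|\leqslant 2\epsilon$ and $\Psi\Phi\leqslant 2\Psi$. For an operator $z$ such that $z^{*}z\in M_{k}(B)$, put $\|z\|_{2} = \|\Psi(z^{*}z)\|^{1/2}$. This seminorm satisfies
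\begin{equation*}
\|\Psi(z^{*}z')\|\leqslant \|z\|_{2}\|z'\|_{2}, \qquad \|cz\|_{2}\leqslant \|c\|\|z\|_{2}, \qquad \|\delta(b)\|_{2}\leqslant 3\|b\|_{2}.
\end{equation*}

Call a product of $j$ contractions of $M_{k}(Y)$ a \emph{word of length $j$}, and let $\nu_{j}$ be the supremum of $\|\delta(w)\|_{2}$ over the words of length at most $j$. By \eqref{eq:leibniz}, $\|\delta(w)w'\|_{2}\leqslant 2\nu_{j}$ if $w$ and $w'$ are words of total length at most $j$. Let $a, b, c, d$ be words of length one. We have $\|\Lambda(a)\|\leqslant \epsilon$, so that
\begin{equation}\label{eq:expansion}
\Lambda(ab) = \delta(a^{*})^{*}\delta(b) + O(\epsilon), \qquad \Lambda(abc) = \delta(a^{*})^{*}\delta(bc) + a\delta(b^{*})^{*}\delta(c) + O(\epsilon).
\end{equation}
For any word $w$, \eqref{eq:leibniz} yields $\|\delta(w)\|_{2}^{2}\leqslant 2\epsilon + 2\|\Psi(w^{*}\Lambda(w))\|$. Consequently,
\begin{equation*}
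\nu_{1}^{2}\leqslant 4\epsilon \quad\text{and}\quad \nu_{2}^{2}\leqslant 4\nu_{1}\nu_{3} + O(\epsilon).
\end{equation*}
On the other hand, $\Phi(abc)$ is a word of length one and $\|\Lambda(abc)\|_{2}\leqslant 4\nu_{2} + O(\epsilon)$. Writing $abc = \Phi(abc) - \Lambda(abc)$ and $dabc = d\Phi(abc) - d\Lambda(abc)$, we get $\nu_{3}\leqslant \nu_{4}\leqslant 13\nu_{2} + O(\epsilon)$. It follows that $\nu_{2}^{2}\leqslant 104\sqrt{\epsilon}\,\nu_{2} + O(\epsilon)$, so that $\nu_{2}$ and $\nu_{4}$ are $O(\sqrt{\epsilon})$.

Let now $w$ and $w'$ be possibly empty words of total length two. By \eqref{eq:expansion},
\begin{equation*}
\|\Psi(w\Lambda(abc)w')\|\leqslant 8\nu_{4}^{2} + O(\epsilon) = O(\epsilon).
\end{equation*}
The element $w\Lambda(abc)w'$ is odd, hence $Q(wQ(abc)w') = Q(wabcw') + O(\epsilon)$. Thus, each of the three maps $m_{0}\circ_{i}m_{0}$ is within $O(\epsilon)$ of $(a, b, c, d, e)\mapsto Q(abcde)$.
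\end{proof}

In the next two lemmata we consider a sequence of such data, indexed by $n\geqslant 2$, with $\epsilon_{n}\leqslant 1/n$. We are also given admissible maps $m_{n}$ such that $\|m_{n} - m_{0, n}\|_{cb}\leqslant 1/n$ and $t_{n} = t(m_{n}) > 0$. Note that $\|m_{n}\|_{cb}\leqslant 2$ and that $t_{n}\to 0$. The index $n$ will often be omitted. For $i = 1, 2$ and a trilinear map $h$ on $Y$, set
\begin{equation*}
\alpha_{i} = t^{-1}(m\circ_{i}m - m\circ_{i+1}m), \qquad \partial_{i}h = m\circ_{i}h + h\circ_{i}m - m\circ_{i+1}h - h\circ_{i+1}m.
\end{equation*}
We want to solve approximately the equations $\partial_{i}h = \alpha_{i}$. To write them in a universal form, consider the $B$-bimodule $\mathcal{Z} = B\otimes_{h}Y^{\otimes_{h}3}\otimes_{h}B$. With the notations $[a, b, c] = 1\otimes a\otimes b\otimes c\otimes 1$ and $\langle abc\rangle = m(a, b, c)$, we define $5$-linear maps into $\mathcal{Z}$ by
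\begin{eqnarray*}
\dd_{1}(a, b, c, d, e) & = & [\langle abc\rangle, d, e] + [a, b, c]de - [a, \langle bcd\rangle, e] - a[b, c, d]e, \\
\dd_{2}(a, b, c, d, e) & = & [a, \langle bcd\rangle, e] + a[b, c, d]e - [a, b, \langle cde\rangle] - ab[c, d, e].
\end{eqnarray*}
For $w = (w_{1}, w_{2})$ in $\mathcal{R} = Y^{\otimes_{h}5}\oplus_{\infty}Y^{\otimes_{h}5}$, put $\dd(w) = \dd_{1}(w_{1}) + \dd_{2}(w_{2})$ and $\alpha(w) = \alpha_{1}(w_{1}) + \alpha_{2}(w_{2})$. These maps are completely bounded, uniformly in $n$.

Given $\kk$, let $\I$ be the injective envelope of the operator system $S^{\kk}$. Its product will be written with a dot. The u.c.p. map $\Phi$ on $B^{\kk}$ fixes $S^{\kk}$ pointwise and agrees with $Q$ on odd elements. Composing it with a u.c.p. extension of the inclusion $S^{\kk}\to \I$, we get a u.c.p. map $q : B^{\kk}\to \I$ with the same two properties. By Lemma \ref{lem:hamana}, the C*-subalgebra $\mathcal{C}$ of $B^{\kk}$ generated by $S^{\kk}$ lies in the multiplicative domain of $q$. In particular, $q$ preserves parity and
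\begin{equation*}
m(a, b, c) = q(abc) = a\cdot b\cdot c \qquad (a, b, c\in Y^{\kk}).
\end{equation*}
The following inequality is the heart of the proof.

\begin{lemma}\label{lem:inequality}
There is a universal constant $K > 0$ such that
\begin{equation*}
\|q(r)\cdot\alpha(w)\cdot q(s)\|\leqslant K\|r\dd(w)s\|
\end{equation*}
whenever $r, s\in \mathcal{C}$ and each of $w_{1}, w_{2}$ is a $\odot$-product of five elements of $Y^{\kk}$.
\end{lemma}

\begin{proof}
We first build a local substitute for a unit. The even part of $S^{\kk}$ multiplies $Y^{\kk}$ into itself, so $\omega = q(r)\cdot\alpha(w)\cdot q(s)$ belongs to the closed right ideal of $\I$ generated by $Y^{\kk}$. Fix $\theta > 0$ and self-adjoint elements $y_{1}, \dots, y_{l}\in Y^{\kk}$ such that $\omega$ is within $\theta$ of $\sum y_{j}\cdot\I$. We replace $\kk$, $\I$ and $q$ by $(l+1)\kk$, $M_{l+1}(\I)$ and $\id\otimes q$, and put $r, s, w$ in the upper left corner. Let $y$ be the self-adjoint matrix with first row $(0, y_{1}, \dots, y_{l})$ which vanishes outside its first row and column. Then $\omega$ is within $\theta$ of $y\cdot\I$.

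For a small $\theta' > 0$, choose continuous functions $g_{0}, g_{1}$ on the real line as follows. The function $g_{0}$ is even with values in $[0, 1]$, vanishes on $[-\theta', \theta']$ and is equal to $1$ outside $[-2\theta', 2\theta']$. The function $g_{1}$ is odd with values in $[-1, 1]$ and is equal to $\pm 1$ outside $[-\theta', \theta']$. Set $v = g_{0}(y)$ and $u = g_{1}(y)$ in $\I$. Since $Y^{\kk}$ is stable under triple products, $u\in Y^{\kk}$. Moreover, $u$ commutes with $v$, $u\cdot u\cdot v = v$, and $\|v\cdot v\cdot\omega - \omega\|\leqslant 2\theta$ if $\theta'$ is small.

Choose contractive representatives of $u$. At each index $n$, define operators on $M_{k_{n}}(Y_{n})$ by $D_{a}x = \langle uxa\rangle$, $\tau x = \langle uux\rangle$ and
\begin{equation*}
G(a)x = \alpha_{2}(u, u, u, x, a), \qquad F(a, b, c)x = \alpha_{2}(u, u, D_{a}x, b, c) + \tau\big((\alpha_{1} + \alpha_{2})(u, x, a, b, c)\big).
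\end{equation*}
By definition of the maps $\alpha_{i}$, we have the exact identities
\begin{equation}\label{eq:rules}
D_{a}\tau = \tau D_{a} + tG(a), \qquad D_{c}D_{b}D_{a} = \tau D_{\langle abc\rangle} + tF(a, b, c).
\end{equation}
They allow us to expand $\Pi = D_{e}D_{d}D_{c}D_{b}D_{a}$ in three ways:
\begin{equation}\label{eq:three}
\begin{split}
\Pi & = \tau^{2}D_{\langle\langle abc\rangle de\rangle} + t\big(\tau F(\langle abc\rangle, d, e) + D_{e}D_{d}F(a, b, c) + D_{e}G(d)D_{\langle abc\rangle} + G(e)D_{d}D_{\langle abc\rangle}\big) \\
& = \tau^{2}D_{\langle a\langle bcd\rangle e\rangle} + t\big(\tau F(a, \langle bcd\rangle, e) + D_{e}F(b, c, d)D_{a} + G(e)D_{\langle bcd\rangle}D_{a}\big) \\
& = \tau^{2}D_{\langle ab\langle cde\rangle\rangle} + t\big(\tau F(a, b, \langle cde\rangle) + F(c, d, e)D_{b}D_{a}\big).
\end{split}
\end{equation}

We now pass to the ultraproduct, where $D_{a}x = u\cdot x\cdot a$ and $\tau x = u\cdot u\cdot x$. For operators on $Y^{\kk}$, write $T\equiv T'$ if $v\cdot Tx = v\cdot T'x$ whenever $\tau x = x$. This relation is preserved by composition with $D_{a}$ on either side, and $\tau T\equiv T\equiv T\tau$ for every $T$. Hence $D_{\langle abc\rangle}$ may be replaced by $D_{c}D_{b}D_{a}$ in any product in which all factors but one are of type $D$. Taking the commutator of the second identity of \eqref{eq:rules} with $\tau$, and dividing by $t$ before passing to the limit, we obtain
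\begin{equation}\label{eq:derivation}
G(\langle abc\rangle)\equiv G(c)D_{b}D_{a} + D_{c}G(b)D_{a} + D_{c}D_{b}G(a).
\end{equation}
Let $\gamma_{j}$ be the product $\Pi$ in which $D$ is replaced by $G$ for the $j$-th of the letters $a, b, c, d, e$. For an operator-valued trilinear map $N$, put
\begin{eqnarray*}
\sigma_{1}N & = & N(\langle abc\rangle, d, e) + D_{e}D_{d}N(a, b, c), \\
\sigma_{2}N & = & N(a, \langle bcd\rangle, e) + D_{e}N(b, c, d)D_{a}, \\
\sigma_{3}N & = & N(a, b, \langle cde\rangle) + N(c, d, e)D_{b}D_{a}.
\end{eqnarray*}
Subtracting consecutive lines of \eqref{eq:three} and dividing by $t$ gives, with $\alpha_{i}$ evaluated at $(a, b, c, d, e)$,
\begin{equation*}
D_{\alpha_{1}}\equiv \sigma_{2}F - \sigma_{1}F - \gamma_{4}, \qquad D_{\alpha_{2}}\equiv \sigma_{3}F - \sigma_{2}F - \gamma_{5}.
\end{equation*}
To absorb $\gamma_{4}$ and $\gamma_{5}$, set $G'(a, b, c) = \frac{1}{2}D_{c}G(b)D_{a} + G(c)D_{b}D_{a}$. By \eqref{eq:derivation},
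\begin{equation*}
\sigma_{1}G'\equiv \tfrac{1}{2}\gamma_{2} + \gamma_{3} + \tfrac{1}{2}\gamma_{4} + \gamma_{5}, \quad \sigma_{2}G'\equiv \tfrac{1}{2}\gamma_{2} + \gamma_{3} + \tfrac{3}{2}\gamma_{4} + \gamma_{5}, \quad \sigma_{3}G'\equiv \tfrac{1}{2}\gamma_{2} + \gamma_{3} + \tfrac{3}{2}\gamma_{4} + 2\gamma_{5}.
\end{equation*}
Therefore, $N = G' - F$ satisfies
\begin{equation}\label{eq:homotopy}
\sigma_{i}N - \sigma_{i+1}N\equiv D_{\alpha_{i}} \qquad (i = 1, 2).
\end{equation}

At each index $n$, define $f : M_{k_{n}}(\mathcal{Z}_{n})\to M_{k_{n}}(B_{n})$ by
\begin{equation*}
f(r'[a, b, c]s') = \Big(u\,N(a, b, c)\big(Q(r')\big) + N(a, b, c)\big(Q(ur')\big)\Big)s'.
\end{equation*}
In every term the variables occur in the order $u, \dots, u, r', a, b, c, s'$. Thus $f$ is a sum of a fixed number of maps $z\mapsto g(u\odot\dots\odot u\odot z)$, with $\|g\|_{cb} = O(1)$. It is therefore well defined, and its norm is bounded by a universal constant $K$.

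Let $r'\in \mathcal{C}$ be such that $u\cdot u\cdot q(r') = q(r')$. We claim that
\begin{equation}\label{eq:claim}
v\cdot q\big(f(r'\dd_{i}(a, b, c, d, e)s)\big) = v\cdot q(r')\cdot\alpha_{i}(a, b, c, d, e)\cdot q(s).
\end{equation}
The even and odd parts of $r'$ satisfy the same assumption, so we treat them separately. If $r'$ is even, set $x = Q(ur') = u\cdot q(r')$. Then $Q(r'a) = D_{a}x$ and $Q(ur'ab) = D_{b}D_{a}x$, and the left-hand side of \eqref{eq:claim} is $v\cdot(\sigma_{i}N - \sigma_{i+1}N)(x)\cdot q(s)$. If $r'$ is odd, set $x = Q(r') = q(r')$. Then $Q(ur'a) = D_{a}x$ and $Q(r'ab) = D_{b}D_{a}x$, and the left-hand side is $u\cdot v\cdot(\sigma_{i}N - \sigma_{i+1}N)(x)\cdot q(s)$. In both cases $\tau x = x$, and \eqref{eq:homotopy} gives the claim.

Finally, let $\tilde{v}$ be the element $g_{0}(y)$ computed in $\mathcal{C}$, so that $q(\tilde{v}) = v$. Applying \eqref{eq:claim} to $r' = \tilde{v}r$, we get
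\begin{equation*}
\|\omega\| - 2\theta\leqslant \|v\cdot v\cdot\omega\|\leqslant \|f(\tilde{v}r\dd(w)s)\|\leqslant K\|r\dd(w)s\|,
\end{equation*}
and $\theta$ was arbitrary.
\end{proof}

Injectivity of $\B(H)$ converts this inequality into a solution of the linearized equations.

\begin{lemma}\label{lem:linear}
There are admissible maps $h_{n}$ such that $\|h_{n}\|_{cb}\leqslant 2K$ and $\lim_{\U}\|\partial_{i}h_{n} - \alpha_{i, n}\|_{cb} = 0$ for $i = 1, 2$.
\end{lemma}

\begin{proof}
Let $\pi_{n}$ and $J_{n} : \mathcal{Z}_{n}\to \B(L_{n})$ be given by Theorem \ref{thm:quoted}(1). We claim that for all $\kk$, $a, b\in S^{\kk}$ and $w\in \mathcal{R}^{\kk}$,
\begin{equation}\label{eq:domination}
\left\|\begin{pmatrix} a & K^{-1}\alpha(w) \\ 0 & b\end{pmatrix}\right\|\leqslant \left\|\begin{pmatrix} \pi(a) & J\dd(w) \\ 0 & \pi(b)\end{pmatrix}\right\|.
\end{equation}
Adding zero rows and columns changes neither side, so we may assume that $w$ is as in Lemma \ref{lem:inequality}. Suppose that the right-hand side is less than $1$, and set $r = (1-aa^{*})^{-1/2}$ and $s = (1-b^{*}b)^{-1/2}$ in $\mathcal{C}$. By \eqref{eq:triangular} we have $\|r\dd(w)s\|\leqslant 1$, whence $\|q(r)\cdot\alpha(w)\cdot q(s)\|\leqslant K$. As $q$ is a $*$-homomorphism on $\mathcal{C}$, \eqref{eq:triangular} shows that the left-hand matrix is a contraction in $M_{2}(\I)$. Its entries are in $S^{\kk}$, so \eqref{eq:domination} follows.

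By Lemma \ref{lem:extension}, there are complete contractions $\Theta_{n} : M_{2}(\B(L_{n}))\to M_{2}(B_{n})$ such that, for every $\kk$, $\Theta$ sends the right-hand matrix of \eqref{eq:domination} to the left-hand one. Let $\Theta_{n}'(z)$ be the upper right entry of $\Theta_{n}(e_{12}\otimes z)$ and set
\begin{equation*}
h_{n}(a, b, c) = K\,Q_{n}\Theta_{n}'J_{n}([a, b, c]).
\end{equation*}
Fix $\kk$. The map $\phi = (\id\otimes q)\circ\Theta$ is a unital complete contraction into $M_{2}(\I)$, hence is u.c.p. It fixes the two diagonal matrix units, and therefore acts entry by entry. Lemma \ref{lem:hamana}, applied to its diagonal entries, shows that $\pi(a)\oplus\pi(b)$ is in its multiplicative domain for all $a, b\in S^{\kk}$. Thus $q\Theta'J(azb) = a\cdot q\Theta'J(z)\cdot b$ for $z\in \mathcal{Z}^{\kk}$. Setting $\tilde{h} = Kq\Theta'J([\cdot, \cdot, \cdot])$, the equality $Kq\Theta'J\dd_{1} = \alpha_{1}$ now reads
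\begin{equation*}
\tilde{h}(\langle abc\rangle, d, e) + \tilde{h}(a, b, c)\cdot d\cdot e - \tilde{h}(a, \langle bcd\rangle, e) - a\cdot\tilde{h}(b, c, d)\cdot e = \alpha_{1}(a, b, c, d, e).
\end{equation*}
The odd part of $\tilde{h}$ is $h$, so taking odd parts gives $\partial_{1}h = \alpha_{1}$. Similarly $\partial_{2}h = \alpha_{2}$. Since $\kk$ is arbitrary, the two limits vanish.

It remains to make $h_{n}$ admissible. Since $m$ is admissible, the maps $\alpha_{i}$ are equivariant for the circle, the operators $\partial_{i}$ commute with its action, $\alpha_{1}^{\dagger} = -\alpha_{2}$ and $(\partial_{1}h)^{\dagger} = -\partial_{2}(h^{\dagger})$. We may therefore replace $h_{n}$ by the average of $(h_{n} + h_{n}^{\dagger})/2$ over the circle.
\end{proof}

We come back to a single projection $P$.

\begin{lemma}\label{lem:newton}
If $\epsilon$ is small enough, there is an admissible map $m$ such that $t(m) = 0$ and $\|m - m_{0}\|_{cb} = O(\epsilon)$.
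\end{lemma}

\begin{proof}
We claim that there is a universal $\epsilon_{1} > 0$ with the following property: if $\epsilon\leqslant \epsilon_{1}$ and if $m$ is admissible with $\|m - m_{0}\|_{cb}\leqslant \epsilon_{1}$, then there is an admissible $m'$ such that
\begin{equation*}
\|m' - m\|_{cb}\leqslant 2Kt(m) \quad\text{and}\quad t(m')\leqslant t(m)/2.
\end{equation*}
Otherwise, choose a counterexample for each $\epsilon_{1} = 1/n$. Necessarily $t_{n} > 0$, so Lemma \ref{lem:linear} applies. But $m_{n}' = m_{n} - t_{n}h_{n}$ satisfies
\begin{equation*}
t(m_{n}')\leqslant t_{n}\max_{i}\|\alpha_{i, n} - \partial_{i}h_{n}\|_{cb} + 8K^{2}t_{n}^{2},
\end{equation*}
which is less than $t_{n}/2$ for some $n$, a contradiction.

By Lemma \ref{lem:associator}, we may assume that $4Kt(m_{0})\leqslant \epsilon_{1}$. The claim can then be applied repeatedly, starting from $m_{0}$. This produces a Cauchy sequence which stays within $4Kt(m_{0})$ of $m_{0}$, and its limit is the required map.
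\end{proof}

For $x, y, z\in X$, put $\{x, y, z\} = m(x, y^{*}, z)$. This element is in $X$ by equivariance, and
\begin{equation}\label{eq:ternary}
\{\{a, b, c\}, d, e\} = \{a, \{d, c, b\}, e\} = \{a, b, \{c, d, e\}\}.
\end{equation}
We now adjust the norm, by a perturbed form of an argument of Zettl \cite{zettl}.

\begin{lemma}\label{lem:tro}
If $\epsilon$ is small enough, there is a linear bijection $\iota$ from $X$ onto a TRO such that $\iota(\{x, y, z\}) = \iota(x)\iota(y)^{*}\iota(z)$ and $\|\iota\|_{cb}, \|\iota^{-1}\|_{cb}\leqslant 1 + O(\epsilon)$.
\end{lemma}

\begin{proof}
Let $x\in M_{k}(X)$ have norm one and put $y = x + x^{*}\in M_{k}(Y)$, a contraction whose spectrum contains $1$. From $y^{3}\geqslant 3y - 2$ we get $Q(y^{3}) = \lambda\Phi(y^{3})\geqslant 3y - 2\lambda$, so that $\|P(xx^{*}x)\|\geqslant 1 - 2\epsilon$. Hence there is $\kappa = 1 + O(\epsilon)$ such that, at all matrix levels,
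\begin{equation*}
\|\{x, y, z\}\|\leqslant \kappa\|x\|\|y\|\|z\|, \qquad \|x\|^{3}\leqslant \kappa\|\{x, x, x\}\|.
\end{equation*}
Suppose that $\vert\cdot\vert$ is a function on $M_{k}(X)$ which is bounded above and below by positive multiples of the norm and satisfies $\vert\{x, x, x\}\vert = \vert x\vert^{3}$. Cubing $j$ times, taking $3^{j}$-th roots and letting $j\to\infty$, we find that
\begin{equation}\label{eq:cubes}
\kappa^{-1/2}\|x\|\leqslant \vert x\vert\leqslant \kappa^{1/2}\|x\|.
\end{equation}

Let $L_{x, y}$ be the operator $z\mapsto \{x, y, z\}$ on $X$. For $T = c + \sum L_{x_{j}, y_{j}}$ with $c\in \C$, set $T^{*} = \overline{c} + \sum L_{y_{j}, x_{j}}$. By \eqref{eq:ternary}, $\{Tx, Tx, Tx\} = \{Tx, x, T^{*}Tx\}$, and therefore $\|T\|^{2}\leqslant \kappa^{2}\|T^{*}T\|$. In particular $\|T\|\leqslant \kappa^{2}\|T^{*}\|$, and the same holds with $T$ and $T^{*}$ exchanged. Thus $T\mapsto T^{*}$ is well defined and bounded, and by \eqref{eq:ternary} the closure $\mathcal{E}$ of this set of operators is a unital Banach $*$-algebra. If $T\in \mathcal{E}$ is self-adjoint, the same inequality gives $\|e^{isT}\|\leqslant \kappa$ for all real $s$ and $\|T\|\leqslant \kappa^{2}\mathrm{r}(T)$. Hence $T$ has real spectrum, and Theorem \ref{thm:quoted}(3) shows that $\mathcal{E}$ is a C*-algebra for an equivalent norm $\|\cdot\|_{*}$. We have $L_{Tx, Tx} = TL_{x, x}T^{*}$ for $T\in \mathcal{E}$, so \eqref{eq:cubes} applies to $\vert x\vert = \|L_{x, x}\|_{*}^{1/2}$.

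Suppose that some $L_{x, x}$ is not positive. Applying to $x$ a multiple of the negative part of $L_{x, x}$, we may assume that $L_{x, x}\leqslant 0$ and $\vert x\vert = 1$. Then $x' = (1 - L_{x, x})x$ satisfies $\vert x'\vert = 2$. However, $x' = P(x - xx^{*}x) + O(\epsilon)$ has norm at most $1 + O(\epsilon)$, which contradicts \eqref{eq:cubes}. Thus $X$ is a left Hilbert $\mathcal{E}$-module for the inner product $L_{x, y}$, and a faithful representation of its linking algebra realizes it as a TRO. The matrix norms of this TRO satisfy \eqref{eq:cubes}, which ends the proof.
\end{proof}

The last lemma is a noncommutative version of the result of \cite{amir} and \cite{isbell}.

\begin{lemma}\label{lem:injective}
If $\epsilon$ is small enough, a $(1+\epsilon)$-injective TRO $Z$ is injective.
\end{lemma}

\begin{proof}
Let $R$ be a projection from $\B(K_{2}, K_{1})$ onto $Z$ with $\|R\|_{cb}\leqslant \lambda = 1+\epsilon$. Extend $\lambda^{-1}R$ to a u.c.p. map $\Phi = V^{*}\rho(\cdot)V$ by Proposition \ref{prop:ucp}, and set $\delta(b) = \rho(b)V - Vb$. The C*-algebra $A$ generated by $Z$ in $\B(K_{1}\oplus K_{2})$ has odd part $Z + Z^{*}$. Each $M_{k}(A)$ has an approximate unit $c_{j}^{*}c_{j}$, where the $c_{j}$ are contractive rectangular matrices over $Z + Z^{*}$, and it converges strongly to $1$. For any contractive matrix $c$ over $Z + Z^{*}$,
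\begin{equation*}
\delta(c)^{*}\delta(c) = \Phi(c^{*}c) - (2\lambda^{-1} - 1)c^{*}c\leqslant 1 - (1 - 2\epsilon)c^{*}c.
\end{equation*}
Given an odd contraction $y\in M_{k}(A)$, apply this to the column with blocks $y$ and $c_{j}(1 - y^{*}y)^{1/2}$. In the limit we get $\|\delta(y)\|^{2}\leqslant 2\epsilon$. An even contraction $b$ is the limit of the products of odd contractions $(bc_{j}^{*})c_{j}$, so $\|\delta_{\vert A}\|_{cb}\leqslant 3\sqrt{2\epsilon}$.

By Theorem \ref{thm:quoted}(2), $V$ is within $O(\sqrt{\epsilon})$ of an operator $V'$ which intertwines the two representations of $A$. Replacing $V'$ by $V'\vert V'\vert^{-1}$, we may assume that it is an isometry. Then $\Phi' = V'^{*}\rho(\cdot)V'$ is u.c.p., fixes $Z$ pointwise, and $\|\Phi' - \Phi\| < 1$. As $I(Z)$ is essential, $\Phi'$ is isometric on it. Therefore $R$ is one-to-one on $I(Z)$, which means that $I(Z) = Z$.
\end{proof}

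\begin{proof}[Proof of Theorem \ref{thm:main}]
Lemmata \ref{lem:newton} and \ref{lem:tro} give a TRO $Z$ and a bijection $\iota$ satisfying the norm estimates and \eqref{eq:product}. The space $Z$ is $\lambda\|\iota\|_{cb}\|\iota^{-1}\|_{cb}$-injective. This constant is $1 + O(\epsilon)$, so $Z$ is injective by Lemma \ref{lem:injective}.
\end{proof}

We now deduce the statement on Banach spaces.

\begin{corollary}
Let $X$ be a real or complex $\PP_{1+\epsilon}$ space, with $\epsilon > 0$ small enough. There is an extremally disconnected compact space $\Omega$ such that the Banach-Mazur distance from $X$ to $C(\Omega)$ is at most $1 + O(\epsilon)$.
\end{corollary}

\begin{proof}
Assume first that $X$ is complex and embed it in $\ell^{\infty}(\Gamma)\subset \B(\ell^{2}(\Gamma))$. The norm and the completely bounded norm of a map into $\ell^{\infty}(\Gamma)$ agree, so Theorem \ref{thm:main} applies. By \eqref{eq:product}, $\|xy^{*}z - zy^{*}x\| = O(\epsilon)$ for contractions $x, y, z\in Z$. In an irreducible representation of the linking algebra of $Z$, Kaplansky's density theorem extends this estimate to the whole corner $\B(K_{2}, K_{1})$. This forces $\dim K_{1} = \dim K_{2} = 1$, since otherwise matrix units give the value $1$. Hence $Z$ embeds completely isometrically in some $\ell^{\infty}(\Gamma')$. Being injective, it is a $\PP_{1}$ space, and is isometric to some $C(\Omega)$ by \cite{hasumi}. This isometry is complete, so it preserves ternary products \cite[Cor 4.4.6]{blm}.

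Let now $X\subset \ell^{\infty}(\Gamma, \mathbb{R})$ be real. Complexifying an operator on $\ell^{\infty}(\Gamma, \mathbb{R})$ does not change its norm, so the first part identifies $X + iX$ with $C(\Omega)$. Let $\sigma$ be the complex conjugation of $X + iX$. We have $P(\sigma(x)\sigma(y)^{*}z) = P(yx^{*}z)$. Taking for $y$ and $z$ the unit of $C(\Omega)$, \eqref{eq:product} gives $\|\sigma(x)\overline{\sigma(1)} - \overline{x}\| = O(\epsilon)\|x\|$ in $C(\Omega)$. In particular $\vert\sigma(1)\vert = 1 + O(\epsilon)$. As $\Omega$ is totally disconnected, $\sigma(1)/\vert\sigma(1)\vert$ has a continuous square root $\beta$, and $\sigma$ is within $O(\epsilon)$ of the conjugation $\sigma'(x) = \beta^{2}\overline{x}$. The operator $(\id + \sigma\sigma')/2$ is within $O(\epsilon)$ of the identity and intertwines $\sigma'$ with $\sigma$. It therefore maps $\beta C(\Omega, \mathbb{R})$ onto $X$.
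\end{proof}

For finite-dimensional $H$, the second corollary is the factorization theorem of \cite{kitaev}.

\begin{corollary}\label{cor:channel}
Let $H$ be any Hilbert space and let $T$ be a u.c.p. map on $\B(H)$ such that $\|T^{2} - T\|_{cb}\leqslant \epsilon$, with $\epsilon > 0$ small enough. There are an injective C*-algebra $A$ and u.c.p. maps $\Delta : A\to \B(H)$ and $\Upsilon : \B(H)\to A$ such that
\begin{equation*}
\|\Delta\Upsilon - T\|_{cb} = O(\epsilon) \quad\text{and}\quad \|\Upsilon\Delta - \id_{A}\|_{cb} = O(\epsilon).
\end{equation*}
If $T$ is normal, then $A$ is a von Neumann algebra and $\Delta$ and $\Upsilon$ can be chosen normal.
\end{corollary}

\begin{proof}
All distances below are taken in completely bounded norm. The formula $2P = \id + (2T - \id)(\id + 4(T^{2} - T))^{-1/2}$ defines a unital hermitian projection $P$ within $O(\epsilon)$ of $T$. Apply Theorem \ref{thm:main} and set $z_{0} = \iota(1)$. By \eqref{eq:product}, $z_{0}z_{0}^{*}$ and $z_{0}^{*}z_{0}$ are within $O(\epsilon)$ of the identity, so $e = (z_{0}z_{0}^{*})^{-1/2}z_{0}\in Z$ is unitary. With the product $xe^{*}y$ and the involution $ex^{*}e$, $Z$ becomes an injective C*-algebra $A$ with unit $e$. The maps
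\begin{equation*}
\Delta_{0}(x) = \iota^{-1}((z_{0}z_{0}^{*})^{1/2}x) \quad\text{and}\quad \Upsilon_{0} = \Delta_{0}^{-1}P
\end{equation*}
are unital and have norm $1 + O(\epsilon)$. They satisfy $\Delta_{0}\Upsilon_{0} = P$ and $\Upsilon_{0}\Delta_{0} = \id_{A}$. By \eqref{eq:product}, they are within $O(\epsilon)$ of their hermitian parts. Proposition \ref{prop:ucp}(2) then gives $\Delta$, and also $\Upsilon$ after composition with a u.c.p. projection onto $A$.

Assume that $T$ is normal. Then $P$ is normal, its range $X$ is weak*-closed, and $\Delta_{0}$ extends to a normal map $\overline{\Delta} : A^{**}\to X$. By \eqref{eq:product}, we have $\overline{\Delta}(xy) = P(\overline{\Delta}(x)\overline{\Delta}(y)) + O(\epsilon)$ for contractive matrices over $A$. This passes to $A^{**}$, one variable at a time. Thus the weak* lower semicontinuous seminorm $\nu = \|\overline{\Delta}(\cdot)\|$ satisfies
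\begin{equation*}
\nu(xy)\leqslant 2\nu(x)\nu(y) + O(\epsilon)\|x\|\|y\|.
\end{equation*}
Call a projection $p\in A^{**}$ \emph{small} if $\nu(p)\leqslant 1/4$. The inequality then forces $\nu(xpy) = O(\epsilon)$ for all contractions $x$ and $y$. Smallness is therefore preserved under subequivalence, orthogonal sums of two projections and increasing limits. Let $z$ be a maximal small projection. If $p$ is small, then so is $z\vee p$, because $z\vee p - z$ is subequivalent to $p$. Hence $z$ is the largest small projection, and it is central.

The map $\overline{\Delta}$ is one-to-one on $A^{**}(1-z)$. Indeed, if $x$ is an element of norm one in its kernel, the spectral projection of $\vert x\vert$ for $[1/2, 1]$ is of the form $yx$ with $\|y\|\leqslant 2$, hence is small, which is absurd. On the other hand, $\Delta_{1}(a) = \overline{\Delta}(a(1-z))$ is within $O(\epsilon)$ of $\Delta_{0}$, so it is a bijection from $A$ onto $X$. It follows that $a\mapsto a(1-z)$ is an isomorphism from $A$ onto the von Neumann algebra $A^{**}(1-z)$, and that $\Delta_{1}$ and $\Delta_{1}^{-1}P$ are normal. Thus $\Delta$ and $\Upsilon$ are within $O(\epsilon)$ of normal maps, hence of their own normal parts. It suffices to replace each of these normal parts $\psi$ by $\psi + \varphi(\cdot)(1 - \psi(1))$, where $\varphi$ is a normal state.
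\end{proof}

Kitaev asks in \cite{kitaev} whether an almost idempotent u.c.p. map must be close to an idempotent one, uniformly in the dimension. This is not the case, so the auxiliary algebra in Corollary \ref{cor:channel} cannot be avoided. A related obstruction to the perturbation of complete order embeddings was found by Eckhardt \cite{eckhardt}.

\begin{example}
Let $d\geqslant 7$, let $\xi_{0}, \dots, \xi_{d}\in \C^{d}$ be unit vectors with $\langle\xi_{i}, \xi_{j}\rangle = -1/d$ for $i\neq j$, and consider the u.c.p. maps between $\C^{d+1}$ and $M_{d}$ given by
\begin{equation*}
\Delta(f) = \frac{d}{d+1}\sum_{i}f_{i}\,\xi_{i}\xi_{i}^{*}, \qquad \Upsilon(x) = (\langle\xi_{i}, x\xi_{i}\rangle)_{i}.
\end{equation*}
The stochastic matrix $\Upsilon\Delta$ has diagonal entries $d/(d+1)$, so $T = \Delta\Upsilon$ satisfies $\|T^{2} - T\|_{cb}\leqslant \|\Upsilon\Delta - \id\|_{cb} = 2/(d+1)$. Suppose that $E$ is an idempotent u.c.p. map on $M_{d}$ with $\|E - T\|_{cb} < 1/2$. With the Choi-Effros product, its range $A$ is a quotient of a C*-subalgebra of $M_{d}$. We have $\|x\| < 2\|\Upsilon(x)\|$ for every non-zero $x\in M_{2}(A)$. If $A$ contained a copy of $M_{2}$, this would fail for $x = \sum e_{ij}\otimes e_{ij}$, since $\|x\| = 2$ and $\|\Upsilon(x)\|\leqslant 1$. So $A$ is commutative and $\dim A\leqslant d$. But $\|\Upsilon E\Delta - \id\| < 1/2 + 4/(d+1)\leqslant 1$, whence $\dim A\geqslant d+1$. Therefore $T$ is at distance at least $1/2$ from every idempotent u.c.p. map on $M_{d}$.
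\end{example}

\end{document}
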